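\documentclass[12pt]{article}
\usepackage[a4paper,margin=0.82in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\area}{\operatorname{area}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\stsys}{\operatorname{stsys}}
\newcommand{\bh}{\mathrm{b}}
\newcommand{\HT}{\mathrm{ht}}

\title{Optimal Area Distortion of Projections in Normed Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\vspace{-3em}

\begin{abstract}
Every $n$-dimensional subspace of a normed space is the range of a linear
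projection that expands $n$-dimensional area by at most $(C\log n)^{n/2}$.
Conversely, we exhibit a subspace such that every Lipschitz retraction onto it
expands some disc by at least $(c\log n)^{n/2}$. Both statements hold for the
Busemann--Hausdorff and the Holmes--Thompson area, so they determine, up to a
factor $C^n$, how far these areas are from being totally convex. The bound
given by John's theorem is $(Cn)^{n/2}$. Our upper bound comes from a Gaussian
extension principle for Lipschitz maps. It also shows that flat discs minimize
area up to $(C\log n)^{n/2}$, and that Finsler tori satisfy the stable systolic
inequality with constant $C\sqrt{n\log n}$.
\end{abstract}

\section{Introduction and main results}\label{sec:intro}

Throughout, $n\ge2$, vector spaces are real, and Finsler metrics are continuous
and reversible. We use $|\cdot|$ for the Euclidean norm and for Lebesgue
measure on $\R^n$. The Euclidean unit ball is $B_2^n$, and $\omega_n=|B_2^n|$.
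The letters $c,C$, with or without subscripts, stand for positive absolute
constants.

For a seminorm $s$ on $\R^n$, let
$K_s=\{\eta:\langle\eta,v\rangle\le s(v)\text{ for all }v\}$ be the convex set
with support function $s$. The Busemann--Hausdorff and Holmes--Thompson
Jacobians of $s$ are
\[
 J_\bh(s)=\frac{\omega_n}{|\{s\le1\}|},\qquad
 J_\HT(s)=\frac{|K_s|}{\omega_n}.
\]
They are nondecreasing in $s$, and $J_\HT\le J_\bh$ by Santal\'o's inequality.
A \emph{surface} in a metric space $(Z,d)$ is a Lipschitz map $u:U\to Z$ on a
bounded open set $U\subset\R^n$. By Kirchheim's theorem \cite{Kirchheim}, for
almost every $x$ there is a seminorm $s_x$ such that
$d(u(x+v),u(x))=s_x(v)+o(|v|)$. Put
\begin{equation}\label{eq:area}
 \area_*(u)=\int_UJ_*(s_x)\,dx,\qquad *\in\{\bh,\HT\}.
\end{equation}
Then $\area_\bh(u)$ is the $n$-dimensional Hausdorff measure of the image,
counted with multiplicity \cite{Kirchheim}. Applied in charts,
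\eqref{eq:area} defines the volumes $\vol_\bh$ and $\vol_\HT$ of a Finsler
$n$-manifold; see \cite{AlvarezThompson} for a survey.

In a Hilbert space, the orthogonal projection onto an $n$-dimensional subspace
does not increase area. An area for which every $n$-dimensional subspace
admits such a linear projection is called \emph{totally convex}
\cite{BES,AlvarezThompson}. The notion arose from Busemann's problem of whether
flat discs in normed spaces minimize area, since total convexity implies that
they do. Hausdorff area is totally convex in codimension one \cite{Busemann},
and Burago and Ivanov \cite{BI2012} proved that flat discs minimize it when
$n=2$. Holmes--Thompson area can fail to be totally convex in codimension two
\cite{BES,BI2002}.

We consider the quantitative problem in arbitrary dimension and codimension.
Set
\[
 \kappa_*(n)=\sup_{\substack{E\subset X\\ \dim E=n}}\
 \inf_{P}\ \sup_{u}\frac{\area_*(P\circ u)}{\area_*(u)},
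\]
where $X$ is any normed space, $P$ is a bounded linear projection of $X$ onto
$E$, and $u$ is a surface of positive area in $X$. Gromov's mass$^*$
\cite{Gromov1983} and the inscribed Riemannian area \cite{Ivanov} are totally
convex, and comparison with the latter through John's theorem gives
$\kappa_*(n)\le(Cn)^{n/2}$. We know of no better general bound in the
literature. The correct order is as follows.

\begin{theorem}\label{thm:main}
There are $c,C>0$ for which the following statements hold for every $n\ge2$.
\begin{enumerate}
\item[\rm(a)] Let $A$ be a nonempty subset of a metric space $Z$, and let $E$ be
an $n$-dimensional normed space. Every $1$-Lipschitz map $f:A\to E$ has a
Lipschitz extension $\Phi:Z\to E$ such that
\[
 \area_\bh(\Phi\circ u)\le(C\log n)^{n/2}\area_\HT(u)
\]
for all surfaces $u$ in $Z$. If $Z$ is a normed space containing $E$ and $f$ is
the identity of $E$, then $\Phi$ can be chosen linear.
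\item[\rm(b)] There is an $n$-dimensional subspace $E$ of some $\ell_\infty^N$,
at Banach--Mazur distance at most $2$ from $\ell_2^n$, such that for every
Lipschitz retraction $r:\ell_\infty^N\to E$ there is an affine surface $u$ with
\[
 \area_\HT(r\circ u)\ge(c\log n)^{n/2}\area_\bh(u)>0.
\]
\end{enumerate}
In particular,
\[
 \sqrt{c\log n}\le\kappa_*(n)^{1/n}\le\sqrt{C\log n},
 \qquad *\in\{\bh,\HT\}.
\]
\end{theorem}

Every projection onto the subspace in (b) has norm at least of order $\sqrt n$.
Thus area can be controlled far better than length.

Burago and Ivanov \cite{BI2002} related the minimality of flat discs to two
problems in Finsler geometry: whether flat metrics are minimal fillings, and
whether their theorem on the volume growth of periodic Riemannian metrics
\cite{BI1995} has a Finsler analogue. Theorem~\ref{thm:main} reduces the
possible loss in all three problems from $(Cn)^{n/2}$ to $(C\log n)^{n/2}$.

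For a Finsler metric on $\mathbb T^n=\R^n/\Z^n$, let $d$ be the lifted distance
on $\R^n$. The stable norm is $\|x\|_{\rm st}=\lim_{t\to\infty}d(0,tx)/t$, and
the stable systole $\stsys$ is its minimum on $\Z^n\setminus\{0\}$.

\begin{corollary}\label{cor:geometry}
Let $\Delta$ be an $n$-dimensional convex polytope in an $n$-dimensional normed
space $E$, and put $\delta_n=(C\log n)^{-n/2}$, with $C$ as in
Theorem~\ref{thm:main}.
\begin{enumerate}
\item[\rm(i)] If $E$ is a subspace of a normed space $X$, then every Lipschitz
$n$-chain in $X$ with coefficients in $\R$, $\Z$ or $\Z/2$ and boundary
$\partial\Delta$ has Holmes--Thompson area at least $\delta_n\vol_\bh(\Delta)$.
\item[\rm(ii)] Let $W$ be a compact connected Finsler $n$-manifold. If some
homeomorphism $\partial W\to\partial\Delta$ is $1$-Lipschitz from the distance
of $W$ to that of $E$, then $\vol_\HT(W)\ge\delta_n\vol_\bh(\Delta)$.
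\item[\rm(iii)] For every Finsler metric on $\mathbb T^n$, the balls $B(0,R)$ of
the universal cover satisfy
\[
 \lim_{R\to\infty}\frac{\vol_\HT B(0,R)}{\omega_nR^n}\ge\delta_n,
 \qquad\text{and}\qquad
 \stsys\le C_1\sqrt{n\log n}\,\vol_\HT(\mathbb T^n)^{1/n}.
\]
\end{enumerate}
\end{corollary}

The same bounds follow with $\bh$ in place of $\HT$. For Riemannian tori, the
optimal constant in the last inequality is the square root of Hermite's
constant \cite{Gromov1999}, which has order $\sqrt n$. Hence our Finsler
constant is optimal up to a factor of order $\sqrt{\log n}$, whereas John's
theorem gives a constant of order $n$.

To prove (a), we show that the area defined by the minimal mean width position
is totally convex with no loss, and then apply the optimal reverse Urysohn
inequality \cite{PaourisPathak,Bizeul}. The scheme of extending linear
functionals, averaging them, and bounding a determinant by a trace is due to
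Burago and Ivanov \cite{BI1995}. They use a John decomposition of the identity.
We use a Gaussian one, whose rotation invariance makes the trace estimate
effective for non-Euclidean tangent norms. In dimension two, areas obtained by
minimizing an energy over $SL_2$ were studied by Lytchak and Wenger
\cite{LytchakWenger}, and another convex area is constructed in \cite{Bernig}.
Part (b) rests on a greedy construction of a large determinant.

\section{A Gaussian extension principle}\label{sec:extension}

Let $g$ be a standard Gaussian vector in $\R^n$ and put $a_n=\E|g|$. For a
seminorm $s$, define
\[
 M(s)=\frac{\E s(g)}{a_n},\qquad
 J_\ell(s)=\inf_{|\det S|=1}M(s\circ S)^n.
\]
Thus $M(s)$ is the mean of $s$ over the unit sphere. Define $\area_\ell$ by
\eqref{eq:area}. Each of the three Jacobians vanishes on degenerate seminorms
and satisfies $J(s\circ T)=|\det T|J(s)$ for every linear map $T$ of $\R^n$.

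\begin{proposition}\label{prop:extension}
In the setting of Theorem~\ref{thm:main}\,{\rm(a)}, the map $f$ has a Lipschitz
extension $\Phi:Z\to E$ such that
\[
 \area_\ell(\Phi\circ u)\le\area_\ell(u)
\]
for all surfaces $u$ in $Z$. If $Z$ is a normed space containing $E$ and $f$ is
the identity of $E$, then $\Phi$ can be chosen linear.
\end{proposition}

\begin{proof}
For a norm $s$, the quantity $M(s\circ S)$ tends to infinity with the operator
norm of $S$, so the infimum defining $J_\ell(s)$ is attained. We may therefore
choose coordinates $E=(\R^n,\|\cdot\|)$ in which
\begin{equation}\label{eq:position}
 J_\ell(\|\cdot\|)=M(\|\cdot\|)=1.
\end{equation}
Let $\xi(x)$ be the gradient of $\|\cdot\|$ at $x$, and put $\xi(x)=0$ on the
null set where the gradient does not exist. Then $\xi$ is a Borel map into the
unit ball of $E^*$.

For every matrix $B$, the function
$t\mapsto\log\E\|(I+tB)g\|-\frac1n\log\det(I+tB)$ has a local minimum at $0$.
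Differentiating, by dominated convergence, gives
$\E\langle\xi(g),Bg\rangle=a_n\tr(B)/n$. Equivalently,
\begin{equation}\label{eq:identity}
 x=\frac n{a_n}\,\E\bigl[\langle\xi(g),x\rangle\,g\bigr],\qquad x\in\R^n.
\end{equation}
This is the known isotropy condition for the minimal mean width position
\cite{GiannopoulosMilman}.

For $\zeta$ in the unit ball of $E^*$, consider the McShane extension
\[
 f_\zeta(z)=\inf_{a\in A}\bigl(\langle\zeta,f(a)\rangle+d(z,a)\bigr).
\]
It is $1$-Lipschitz on $Z$ and equals $\langle\zeta,f\rangle$ on $A$. For fixed
$z$, it is a bounded upper semicontinuous function of $\zeta$. Set
\begin{equation}\label{eq:Phi}
 \Phi(z)=\frac n{a_n}\,\E\bigl[f_{\xi(g)}(z)\,g\bigr].
\end{equation}
This map is $n$-Lipschitz by \eqref{eq:position}, and it extends $f$ by
\eqref{eq:identity}.

Let $u:U\to Z$ be a surface. By the theorems of Rademacher and Fubini, almost
every $x\in U$ has the following property: the seminorm $s=s_x$ exists, and for
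almost every $g$ the function $f_{\xi(g)}\circ u$ is differentiable at $x$. Fix
such an $x$ and denote this derivative by $\eta(g)$. Since $f_{\xi(g)}$ is
$1$-Lipschitz, $\eta(g)\in K_s$. By dominated convergence, $\Phi\circ u$ is
differentiable at $x$, and its derivative $D$ is given by
\begin{equation}\label{eq:derivative}
 Dv=\frac n{a_n}\,\E\bigl[\langle\eta(g),v\rangle\,g\bigr],
 \qquad \eta(g)\in K_s\ \text{almost surely}.
\end{equation}

Let $|\det S|=1$. By polar decomposition, there is an orthogonal matrix $O$ such
that $DSO$ is symmetric and positive semidefinite. The inequality of
arithmetic and geometric means, followed by \eqref{eq:derivative} and the
rotation invariance of $g$, yields
\[
 |\det D|^{1/n}\le\frac{\tr(DSO)}n
 =\frac{\E\langle\eta(g),SOg\rangle}{a_n}
 \le\frac{\E\,s(SOg)}{a_n}=M(s\circ S).
\]
Taking the infimum over $S$ and using \eqref{eq:position}, we obtain
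\[
 J_\ell(\|D\,\cdot\,\|)=|\det D|\le J_\ell(s_x).
\]
Integration over $U$ proves the first assertion.

Now suppose that $Z$ is a normed space containing $E$. Let $\gamma$ be the law
of $g$. The operator $x\mapsto\langle\xi(\cdot),x\rangle$ from $E$ to
$L_\infty(\gamma)$ has norm at most one. As $L_\infty(\gamma)$ is $1$-injective,
it extends to an operator $V:Z\to L_\infty(\gamma)$ of norm at most one. By
\eqref{eq:identity},
\[
 Pz=\frac n{a_n}\,\E\bigl[(Vz)(g)\,g\bigr]
\]
is a bounded projection onto $E$. The image of a surface $u$ lies in a
separable subspace $Z_0$. Choose representatives of $Vz$, linearly over
$\mathbb Q$, for $z$ in a countable dense $\mathbb Q$-subspace of $Z_0$. For
almost every $g$, the map $z\mapsto(Vz)(g)$ then extends to a linear functional
of norm at most one on $Z_0$. Using these functionals in place of $f_{\xi(g)}$,
the preceding argument applies to $P\circ u$.
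\end{proof}

We now quote the optimal reverse Urysohn inequality. For every
origin-symmetric convex body $K\subset\R^n$ with support function $h_K$, there
is a matrix $S$ with $|\det S|=1$ such that
\begin{equation}\label{eq:urysohn}
 M(h_K\circ S)\le C_0\sqrt{\log n}\,
 \left(\frac{|K|}{\omega_n}\right)^{1/n}.
\end{equation}
See Paouris and Pathak \cite{PaourisPathak} and Bizeul \cite{Bizeul}; the latter
also explains how to derive it from the work of Bizeul and Klartag
\cite{BizeulKlartag}.

\begin{proof}[Proof of Theorem~\ref{thm:main}\,{\rm(a)}]
Let $s$ be a norm, and let $\sigma$ be the uniform probability measure on the
sphere. Polar coordinates and Jensen's inequality give
\[
 J_\bh(s)^{-1}=\int s^{-n}\,d\sigma\ge M(s)^{-n}.
\]
Applying this to $s\circ S$ for all $S$ with $|\det S|=1$, and applying
\eqref{eq:urysohn} to $K_s$, we find
\begin{equation}\label{eq:comparison}
 J_\bh(s)\le J_\ell(s)\le(C_0^2\log n)^{n/2}J_\HT(s).
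\end{equation}
This is trivially true for degenerate seminorms as well. Hence the map of
Proposition~\ref{prop:extension} satisfies
\[
 \area_\bh(\Phi\circ u)\le\area_\ell(\Phi\circ u)\le\area_\ell(u)
 \le(C_0^2\log n)^{n/2}\area_\HT(u).\qedhere
\]
\end{proof}

\section{The determinant construction}\label{sec:construction}

Put $\rho_k=\sqrt{\log(ek)/k}$, which decreases for $k\ge1$. There is $c_0>0$
such that, if $\theta$ is uniform on the unit sphere of a Euclidean space of
dimension at most $k$ and $w$ is a unit vector of that space, then
\begin{equation}\label{eq:cap}
 \mathbb P\{|\langle\theta,w\rangle|\ge c_0\rho_k\}\ge1/k.
\end{equation}
To see this, write $\theta$ as a normalized Gaussian vector. The probability is
smallest in dimension $k$. For large $k$, we use
\[
 \mathbb P\{|g_1|\ge\sqrt{\log k}\}
 -\mathbb P\{g_1^2+\dots+g_k^2>4k\}\ge1/k,
\]
and the finitely many remaining cases follow by decreasing $c_0$.

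\begin{lemma}\label{lem:determinant}
Let $q_1,\ldots,q_N\in\R^n$ and $\xi_1,\ldots,\xi_N\in B_2^n$. There are
$\varphi_1,\ldots,\varphi_N\in\R^n$ with $\|\varphi_j\|_1\le1$ such that
\[
 \Bigl|\det\sum_{j=1}^Nq_j\varphi_j^{\mathsf T}\Bigr|
 \ge\Bigl(\frac{c_0\rho_n}{128}\Bigr)^n
 \Bigl|\det\sum_{j=1}^Nq_j\xi_j^{\mathsf T}\Bigr|.
\]
\end{lemma}

\begin{proof}
We may assume that the $q_j$ are nonzero and span $\R^n$. The assertion is
unchanged when an invertible matrix is applied to all the $q_j$. Minimize
$\sum_j|Tq_j|$ subject to $|\det T|=1$, take the first variation, and rescale.
This puts the vectors in Lewis's position \cite{Lewis}:
\[
 q_j=b_ju_j,\qquad b_j>0,\qquad |u_j|=1,\qquad
 \sum_jb_ju_ju_j^{\mathsf T}=I.
\]
The nuclear norm of $\sum_jq_j\xi_j^{\mathsf T}$ is now at most
$\sum_jb_j=n$, so its determinant has absolute value at most one.

We construct linearly independent vectors $v_1,\ldots,v_n$, each a linear
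combination of the $q_j$, in successive stages. At the start of a stage, let
$H$ be the orthogonal complement of the vectors already chosen, let $P_H$ be the
orthogonal projection onto $H$, and let $k=\dim H\ge1$. The stage will produce
$\lceil k/4\rceil$ further vectors with two properties:
\begin{enumerate}
\item[(1)] each has distance at least $c_0\rho_n/8$ from the span of all its
predecessors;
\item[(2)] for every $j$, the absolute values of the coefficients of $q_j$ in
the vectors of this stage sum to at most one.
\end{enumerate}

During the stage, ignore the indices with $P_Hu_j=0$, and put
\[
 \beta_j=b_j|P_Hu_j|^2,\qquad w_j=\frac{P_Hu_j}{|P_Hu_j|}.
\]
Then $\sum_j\beta_jw_jw_j^{\mathsf T}=P_H$ and $\sum_j\beta_j=k$. Each new
vector will have the form
\begin{equation}\label{eq:column}
 v=\sum_j\tau_j|P_Hu_j|\,q_j,\qquad \sum_j\beta_j|\tau_j|=\frac14,
\end{equation}
so that $P_Hv=\sum_j\tau_j\beta_jw_j$.

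Suppose that $i<k/4$ vectors have been chosen in this stage. Let $t_j$ be the
sum of the numbers $|\tau_j|$ used for them, and assume inductively that
$t_j\le1$. Let $H'\subseteq H$ be the orthogonal complement of all vectors chosen
so far. Since $\dim H'=k-i$ and $\sum_j\beta_jt_j=i/4$,
\[
 \sum_j\beta_j(1-t_j)|P_{H'}w_j|^2\ge k-i-\frac i4\ge\frac k2.
\]
The indices with $|P_{H'}w_j|<1/2$ contribute at most $k/4$ to this sum.
Therefore the weights $\beta_j(1-t_j)$ of the other indices sum to at least
$k/4$. Averaging by means of \eqref{eq:cap}, we find a unit vector $\theta\in H'$
for which
\[
 \sum_{j\in G}\beta_j(1-t_j)\ge\frac14,\qquad
 G=\{j:|\langle\theta,w_j\rangle|\ge c_0\rho_k/2\}.
\]
We can thus choose the $\tau_j$ in \eqref{eq:column} so that they vanish outside
$G$, satisfy $|\tau_j|\le1-t_j$, and have the signs of
$\langle\theta,w_j\rangle$. Then
\[
 \langle\theta,v\rangle=\sum_j\tau_j\beta_j\langle\theta,w_j\rangle
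 \ge\frac{c_0\rho_k}8\ge\frac{c_0\rho_n}8.
\]
As $\theta$ is orthogonal to all the predecessors of $v$, this proves (1). The
restriction $|\tau_j|\le1-t_j$ preserves (2).

Let $k_p$ be the value of $k$ at stage $p\ge1$. Then $k_1=n$ and
$k_{p+1}\le3k_p/4$, and the construction ends when $k$ reaches zero. Multiply
the vectors of stage $p$ by $2^{-p}$, and use the resulting $n$ vectors as the
columns of a matrix. By (2), this matrix has the form
$\sum_jq_j\varphi_j^{\mathsf T}$ with $\|\varphi_j\|_1\le\sum_p2^{-p}\le1$.
Moreover,
\[
 \sum_pp\,(k_p-k_{p+1})=\sum_pk_p\le4n.
\]
By (1), the absolute value of its determinant is at least
$2^{-4n}(c_0\rho_n/8)^n$.
\end{proof}

We shall use the following consequence of Brouwer's fixed point theorem twice.
If $h:\varepsilon B_2^n\to\R^n$ is continuous and $|h(x)-x|\le\varepsilon/2$
everywhere, then the image of $h$ contains $\frac\varepsilon2B_2^n$. When $h$ is
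Lipschitz, the area formula then gives
\begin{equation}\label{eq:brouwer}
 \int_{\varepsilon B_2^n}|\det Dh|\ge2^{-n}|\varepsilon B_2^n|.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}\,{\rm(b)}]
Let $\xi_1,\ldots,\xi_N$ be a $1/2$-net of the Euclidean unit sphere. Put
\[
 \iota x=(\langle\xi_j,x\rangle)_{j=1}^N,\qquad \|x\|=\|\iota x\|_\infty.
\]
Then $|x|/2\le\|x\|\le|x|$, and $\iota$ identifies $E=(\R^n,\|\cdot\|)$ with a
subspace of $\ell_\infty^N$. A Lipschitz retraction is a Lipschitz map
$r:\R^N\to\R^n$ with $r\circ\iota=\mathrm{id}$.

For all sufficiently small $y\in\R^N$, estimate \eqref{eq:brouwer} applies, with
$\varepsilon=1$, to $h(x)=r(\iota x+y)$. For almost every such $y$, the map $r$
is differentiable at $\iota x+y$ for almost every $x$. Hence there is a point
$z$ at which $r$ has a derivative $Q$ satisfying $|\det(Q\iota)|\ge2^{-n}$.

Let $q_1,\ldots,q_N$ be the columns of $Q$, so that
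$Q\iota=\sum_jq_j\xi_j^{\mathsf T}$. Take the vectors $\varphi_j$ of
Lemma~\ref{lem:determinant} and define
$Lx=(\langle\varphi_j,x\rangle)_{j=1}^N$. Then
\[
 \|Lx\|_\infty\le\|x\|_\infty,\qquad
 |\det(QL)|\ge\Bigl(\frac{c_0\rho_n}{256}\Bigr)^n.
\]
In particular, $L$ is injective. Let $u(x)=z+Lx$ for $|x|<\varepsilon$. By
monotonicity of $J_\bh$,
\[
 0<\area_\bh(u)\le\frac{\omega_n}{2^n}\,|\varepsilon B_2^n|
 \le\Bigl(\frac3{\sqrt n}\Bigr)^n|\varepsilon B_2^n|.
\]
For small $\varepsilon$, estimate \eqref{eq:brouwer} also applies to
$h(x)=(QL)^{-1}\bigl(r(z+Lx)-r(z)\bigr)$. Since $J_\HT(\|\cdot\|)\ge2^{-n}$, it
gives
\[
 \area_\HT(r\circ u)\ge4^{-n}|\det(QL)|\,|\varepsilon B_2^n|.
\]
The ratio of the two areas is therefore at least
$\bigl(c_0\sqrt{\log(en)}/3072\bigr)^n$.
\end{proof}

The estimates for $\kappa_*(n)$ follow from (a), (b), and $J_\HT\le J_\bh$.

\section{Fillings and tori}\label{sec:consequences}

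Each part of Corollary~\ref{cor:geometry} follows by applying
Theorem~\ref{thm:main}\,(a) and checking that the resulting map has degree one.

\begin{proof}[Proof of Corollary~\ref{cor:geometry}]
For (i), write the chain as $\sum_i\lambda_iu_i$, where the $u_i$ are Lipschitz
simplices; its area is $\sum_i|\lambda_i|\area_\HT(u_i)$. Let $P:X\to E$ be the
projection of Theorem~\ref{thm:main}\,(a). The chain
$\sum_i\lambda_i(P\circ u_i)$ lies in $E$ and has boundary $\partial\Delta$, so
it has degree one over the interior of $\Delta$. Thus
$\sum_i|\lambda_i|\,\#(P\circ u_i)^{-1}(y)\ge1$ for almost every $y\in\Delta$,
and
\[
 \vol_\bh(\Delta)\le\sum_i|\lambda_i|\area_\bh(P\circ u_i)
 \le\delta_n^{-1}\sum_i|\lambda_i|\area_\HT(u_i).
\]

For (ii), extend the boundary homeomorphism to a map $\Phi:W\to E$ as in
Theorem~\ref{thm:main}\,(a). Its degree modulo $2$ over the interior of $\Delta$
is one, so $\Phi(W)\supseteq\Delta$. Apply the area estimate in disjoint charts
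that cover almost all of $W$, and sum.

For (iii), let $Z=(\R^n,d)$, $A=\Z^n$ and $E=(\R^n,\|\cdot\|_{\rm st})$. By
subadditivity, $\|k\|_{\rm st}\le d(0,k)$ for $k\in\Z^n$, so the inclusion
$f:A\to E$ is $1$-Lipschitz. The periodicity of $d$ gives
$f_\zeta(z+k)=f_\zeta(z)+\langle\zeta,k\rangle$. Hence, by
\eqref{eq:identity}, the extension \eqref{eq:Phi} satisfies
\[
 \Phi(z+k)=\Phi(z)+k,\qquad k\in\Z^n.
\]
It descends to a map $\mathbb T^n\to E/\Z^n$ of degree one, which is surjective.
Let $B_E$ be the stable unit ball, measured in the original coordinates, where
$\Z^n$ has covolume one. As in (ii),
\begin{equation}\label{eq:torus}
 \vol_\HT(\mathbb T^n)\ge\delta_n\vol_\bh(E/\Z^n)
 =\frac{\delta_n\omega_n}{|B_E|}.
\end{equation}
Since $d(0,x)/\|x\|_{\rm st}\to1$ as $x\to\infty$, counting fundamental domains
shows that
\[
 \lim_{R\to\infty}R^{-n}\vol_\HT B(0,R)=|B_E|\vol_\HT(\mathbb T^n).
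\]
This proves the growth estimate. Finally, Minkowski's theorem gives
$\stsys^n|B_E|\le2^n$. Together with \eqref{eq:torus}, this yields
\[
 \stsys\le2(\delta_n\omega_n)^{-1/n}\vol_\HT(\mathbb T^n)^{1/n}
 \le C_1\sqrt{n\log n}\,\vol_\HT(\mathbb T^n)^{1/n}.\qedhere
\]
\end{proof}

\paragraph{The scope of the lower bound.}
Theorem~\ref{thm:main} determines the order of the optimal constant for linear
projections, Lipschitz retractions and Lipschitz extensions. We do not prove
that the factor $\delta_n$ in Corollary~\ref{cor:geometry} is optimal, and our
results do not decide whether flat discs are exact minimizers. Part (b) shows
that a better order for flat discs cannot be obtained from a single retraction
that controls the areas of all surfaces.

\end{document}
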